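\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\PH}{\mathrm{PH}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}

\title[Emergence almost everywhere]{Emergence almost everywhere for partially hyperbolic diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study attractors with a one-dimensional strong unstable direction, making no assumption on the remaining directions. For a $C^1$-dense set of diffeomorphisms having such an attractor, we show that Lebesgue almost every point of the basin has stretched exponential pointwise emergence. In particular, diffeomorphisms without any physical measure are $C^1$-dense among the strongly partially hyperbolic diffeomorphisms of any closed three-manifold.
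\end{abstract}

\maketitle

\section{Introduction}

Berger \cite{Be17} proposed emergence as a count of the probability measures needed to describe the statistics of a dynamical system to a given precision. Its pointwise version, due to Kiriki, Nakano and Soma \cite{KNS}, measures the size of the set of limit points of the empirical measures
\begin{equation}\label{eq:emp}
\delta_x^n=\frac1n\sum_{j=0}^{n-1}\delta_{f^j(x)}
\end{equation}
of a single orbit. A point of \emph{high} emergence is one for which this set has infinite upper box dimension. Such a point is in particular \emph{irregular}: the sequence \eqref{eq:emp} diverges.

In the presence of hyperbolicity, points of high emergence are abundant in the sense of dimension. They have full Hausdorff dimension for mixing subshifts of finite type \cite{NZ}. Zelerowicz \cite{Z} proved the same for every $C^{1+\alpha}$ diffeomorphism with a hyperbolic SRB measure.

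The question behind these results, which goes back to Ruelle \cite{Ru} and Takens \cite{Ta}, is whether such behavior can be seen by the \emph{volume}, and for how many systems. Kiriki and Soma \cite{KS} found open sets of irregular points for a dense subset of the Newhouse domain, and these points can be given high emergence \cite{KNS,BeBi}. Extreme oscillation at almost every point occurs for some quadratic maps \cite{HK} and rational maps \cite{Tal}. These constructions rely on homoclinic tangencies or on critical points; see \cite{Be26} for a survey.

For hyperbolic and partially hyperbolic attractors most results go in the opposite direction. Physical measures exist for $C^{1+\alpha}$ hyperbolic attractors \cite{Bo}, for $C^1$-generic ones \cite{Qiu}, and for large classes of smooth partially hyperbolic ones \cite[Chapter 11]{BDV}. A special partially hyperbolic example without physical measures is given in \cite{CYZ}.

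In this paper we show that \emph{every} diffeomorphism with a one-dimensional strong unstable bundle is a $C^1$ limit of diffeomorphisms for which the points of high emergence have \emph{full volume} (Theorem A). The center may have any dimension and any behavior. We assume neither transitivity nor any form of specification, and no horseshoes are used.

Two earlier ideas enter the proof. One is that instability of statistics can be turned into divergence of \eqref{eq:emp} \cite{HK,Tal}. The other is the use of longer and longer time averages with smaller and smaller weights. Bramson and Kalikow \cite{BK} introduced it to obtain non-unique $g$-measures, and Quas \cite{Qu} applied it to $C^1$ expanding circle maps. The main new ingredient is a relay (Proposition \ref{prop:relay}). It modifies a diffeomorphism so that the effects of finitely many given perturbations can be reproduced by much smaller ones.

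\subsection{Structure of the paper}
Section \ref{sec:setting} contains the definitions and the statements of Theorems A and B. Section \ref{sec:B} is devoted to the proof of Theorem B. We deduce Theorem A from it in Section \ref{sec:em}.

\section{The setting and the main results}\label{sec:setting}

Let $M$ be a closed Riemannian manifold of dimension at least two, with normalized volume $\Leb$. Let $U\subset M$ be a nonempty open set; $U=M$ is allowed. We denote by $\PH(U)$ the $C^1$-open set of $C^1$ diffeomorphisms $f$ of $M$ such that:
\begin{enumerate}
\item[\textbf{H1.}] $f(\overline U)\subset U$;
\item[\textbf{H2.}] on $\Lambda_f=\bigcap_{n\ge0}f^n(\overline U)$ there is a continuous invariant splitting $E^{cs}\oplus E^u$ with $\dim E^u=1$, and for some $n\geq 1$,
\[
\|Df^n_{|E^u(x)}\|>\max\{1,\|Df^n_{|E^{cs}(x)}\|\}\quad\text{for all }x\in\Lambda_f .
\]
\end{enumerate}

Let $\mathcal P(M)$ be the space of Borel probability measures, with the first Wasserstein metric
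\[
d_W(\mu,\nu)=\sup\Big\{\int h\,d\mu-\int h\,d\nu : h\text{ is $1$-Lipschitz}\Big\}.
\]
The \emph{pointwise emergence} $\mathscr E_{f,x}(\epsilon)$ is the least $N$ for which there are $\mu_1,\dots,\mu_N\in\mathcal P(M)$ with
\[
\limsup_{n\to\infty}\min_{j}d_W(\delta_x^n,\mu_j)\le\epsilon .
\]
The \emph{metric emergence} $\mathscr E_{f,\Leb}(\epsilon)$ is defined in the same way, with the minimum replaced by its integral with respect to $\Leb$. As in \cite{Be17,KNS}, an emergence $\mathscr E$ is \emph{high} if $\limsup_{\epsilon\to0}\log\mathscr E(\epsilon)/(-\log\epsilon)=\infty$.

\begin{thmA}
For every $g$ in a $C^1$-dense subset of $\PH(U)$,
\[
\limsup_{\epsilon\to0}\frac{\log\log\mathscr E_{g,x}(\epsilon)}{-\log\epsilon}\ \ge\ 1
\qquad\text{for Lebesgue almost every }x\in U.
\]
The same inequality holds for the metric emergence of $g$.
\end{thmA}

Recall that $\mu$ is a \emph{physical measure} if $\delta_x^n\to\mu$ on a set of positive volume. We single out two cases of Theorem A.

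\begin{cor}
Consider the diffeomorphisms of $M$ with a partially hyperbolic splitting $TM=E^{cs}\oplus E^u$, $\dim E^u=1$. A $C^1$-dense set of them have high emergence at almost every point, and hence no physical measure.
\end{cor}

This covers all diffeomorphisms of three-manifolds with a partially hyperbolic splitting into three line bundles. It also covers a neighborhood of every toral automorphism with a simple dominant eigenvalue.

\begin{cor}
Every diffeomorphism with a hyperbolic attractor of unstable dimension one is a $C^1$ limit of diffeomorphisms for which almost every point in the basin of the continuation of the attractor has high emergence.
\end{cor}

Theorem A follows from a more precise statement, in which almost all orbits oscillate in unison.

\begin{thmB}
Every nonempty $C^1$-open subset of $\PH(U)$ contains a diffeomorphism $g$ with the following property. There are numbers $\epsilon_k\to0$, $\alpha_k\to1$ and finite families $\mathcal F_k$ of open subsets of $\mathcal P(M)$ such that:
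\begin{enumerate}
\item $\#\mathcal F_k\ge\exp(\epsilon_k^{-\alpha_k})$;
\item distinct elements of $\mathcal F_k$ are at distance at least $\epsilon_k$;
\item for each $\cO\in\bigcup_k\mathcal F_k$ there are times $n_j\to\infty$ at which the empirical measures of $g$ satisfy
\[
\sum_j\Leb\{x\in U:\delta_x^{n_j}\notin\cO\}<\infty .
\]
\end{enumerate}
\end{thmB}

\begin{remark}
In this generality ``dense'' cannot be replaced by ``generic'' \cite{Qiu}, nor $C^1$ by $C^{1+\alpha}$ \cite{Bo}. Our estimate is for the upper limit in $\epsilon$, whereas the dimension results of \cite{NZ,Z} concern super-polynomial growth along all scales. The proof uses $\dim E^u=1$, and we make no claim without this assumption.
\end{remark}

\section{Proof of Theorem B}\label{sec:B}

\subsection{Summary of the proof}
We first perturb $f$ only along its unstable leaves. Such a perturbation, which we call a kick, is merely continuous across the leaves. To each kick $Y$ we attach a compact set $\cS(Y)$ of $f$-invariant measures. In Proposition \ref{prop:real} we turn $Y$ into a smooth perturbation, which acts at a very small scale and whose effect appears many iterates later. Its $C^1$ size is controlled by the leafwise derivative of $Y$ alone, and its typical statistics are close to $\cS(Y)$.

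In Lemma \ref{lem:signal} we construct very weak kicks, called signals, which can be recognized from time averages whatever the center dynamics is. There are exponentially many of them. This gives the families $\mathcal F_k$.

Signals have a second use. Given kicks $Y_1,\dots,Y_p$, we build a single kick which applies $Y_b$ when it recognizes signal $b$ in the past of the orbit, and applies $Y_1$ otherwise. For the resulting diffeomorphism, signal $b$ has almost the same effect as $Y_b$ had for $f$, although it is far smaller. Iterating, we obtain a $C^1$-convergent sequence of diffeomorphisms whose typical statistics keep jumping between prescribed targets.

\subsection{Cones}
Start with a $C^\infty$ element $f_0$ of the given open set. We may work in $f_0^k(U)$ instead of $U$, since every orbit starting in $U$ enters this set for all maps near $f_0$. We may also change the Riemannian metric to an adapted one \cite{Go}. From now on, linear maps are measured in the Hilbert--Schmidt norm.

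The usual cone construction gives a small $C^1$ neighborhood $\cN\subset\PH(U)$ of $f_0$, a cone field $\cC$ around $E^u$ on a neighborhood of $\overline U$, and constants $\lambda,C_0>1$ with the following property. If $G$ is a composition of $j$ maps from $\cN$ and $v\in\cC_x$, then
\begin{equation}\label{eq:cone}
DG\,v\in\cC,\qquad |DG\,v|\ge\lambda^j|v|,\qquad |DG\,v|\ge C_0^{-1}\|DG_x\|\,|v| ,
\end{equation}
and the angular width of $DG(\cC_x)$ tends to zero uniformly as $j\to\infty$. Consequently, the norms $\|DG_x\|$ are multiplicative under composition, up to a bounded factor. Moreover, for large $j$ the map $DG_x/\|DG_x\|$ is close to a rank one map with image in $DG(\cC_x)$.

Until Section \ref{sec:end} we fix a $C^\infty$ map $f\in\cN$. We write $\Lambda=\Lambda_f$, and $e$ for a unit vector in $E^u$. None of our formulas depends on the sign of $e$. Constants $C$ may depend on $f$, and constants $C_R,c_R$ may depend on $f$ and on a parameter $R$.

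\subsection{Kicks}
The set $\Lambda$ is laminated by strong unstable leaves $W(y)$, and every Lipschitz curve in $\Lambda$ tangent to $E^u$ lies in one leaf. A \emph{segment} $I$ is a compact arc of a leaf. We write $|I|$ for its length and $d^u$ for the distance along leaves.

We use the non-stationary linearization of one-dimensional expanding laminations \cite{KL,GK}. It provides $C^\infty$ diffeomorphisms $\Phi_y:E^u(y)\to W(y)$, depending continuously on $y\in\Lambda$ in the $C^\infty$ topology on compact sets, such that
\[
\Phi_y(0)=y,\qquad D\Phi_y(0)=\mathrm{Id},\qquad f\circ\Phi_y=\Phi_{f(y)}\circ Df ,
\]
and $\Phi_z^{-1}\circ\Phi_y$ is affine for $z\in W(y)$. Thus the leaves are affine lines, and $f$ is affine on them.

For a vector field $Y$ on $\Lambda$ tangent to $E^u$, let $Y'$ be its derivative in an affine coordinate on the leaf. This is a well defined function on $\Lambda$. We call $Y$ a \emph{kick} if $Y$ and $Y'$ are continuous, $Y'$ is uniformly Lipschitz along leaves, and
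\[
|Y'|\le\delta_*:=\tfrac12\log\lambda .
\]
A kick is \emph{$R$-bounded} if $|Y|\le R$ and $Y'$ is $R$-Lipschitz along leaves. Let $\phi_Y^s$ be the flow of $Y$, and set
\[
\phi_Y=\phi^1_Y,\qquad F=F_Y=f\circ\phi_Y,\qquad J=J_Y=\int_0^1Y'\circ\phi_Y^s\,ds .
\]
The map $F$ is a homeomorphism of $\Lambda$, and $e^{J}$ is the derivative of $\phi_Y$ in affine coordinates. We write $|DF|$ for the derivative of $F$ along leaves with respect to length.

\begin{lem}\label{lem:H}
Let $Y$ be a kick with $|Y|\le R$.
\begin{enumerate}
\item The limit $H=\lim_j f^{-j}\circ F^j$ exists, $H\circ F=f\circ H$, and for $j\ge0$,
\[
d^u(H,f^{-j}\circ F^j)\le(1-\lambda^{-1})^{-1}\lambda^{-j}\sup|Y| .
\]
\item $|DF^j|\ge c_R\lambda^{j/2}$ for all $j\ge0$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $d^u(f^{-j-1}F^{j+1},f^{-j}F^j)\le\lambda^{-j}\sup|Y|$, which gives (1). In particular $F^j(y)$ stays within leaf distance $CR$ of $f^j(H(y))$. In the charts $\Phi_{f^j(H(y))}$ each step of $F$ has derivative at least $\lambda e^{-\delta_*}=\lambda^{1/2}$. These charts have bounded distortion within distance $CR$ of their centers, which gives (2).
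\end{proof}

For a segment $I$, let $m_I$ be the probability measure on $I$ whose density $\rho$ with respect to affine length satisfies
\begin{equation}\label{eq:rho}
\log\frac{\rho(y)}{\rho(z)}=\sum_{k\ge1}\big(J(F^{-k}z)-J(F^{-k}y)\big).
\end{equation}
By Lemma \ref{lem:H}(2) the series converges, $m_I$ depends continuously on $I$, and $F_*m_I=m_{F(I)}$.

Following Pesin and Sinai \cite{PS}, we call an $F$-invariant probability measure a \emph{$u$-state} of $Y$ if it is an integral of absolutely continuous measures on segments. An absolutely continuous measure on a segment is close in total variation to a convex combination of measures $m_I$ over any sufficiently fine subdivision. Pushing forward by $F^j$ and letting $j\to\infty$, one obtains the standard facts (compare \cite[Section 11.2]{BDV}):
\begin{itemize}
\item for every $r\ge1$, each $u$-state is an integral of measures $m_I$ with $r\le|I|\le2r$;
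\item each limit of measures $\frac1T\sum_{t<T}F^t_*m_{I_T}$ with $1\le |I_T|\le2$ and $T\to\infty$ is a $u$-state;
\item the $u$-states form a nonempty compact convex set, which contains the ergodic components of its elements.
\end{itemize}
We define the compact set of $f$-invariant measures
\[
\cS(Y)=\cS_f(Y)=\{H_*\mu:\mu\text{ is a $u$-state of }Y\}.
\]
By Lemma \ref{lem:H}(1), every $u$-state satisfies
\begin{equation}\label{eq:Hmu}
d_W(H_*\mu,f^{-j}_*\mu)\le C\lambda^{-j}\sup|Y| .
\end{equation}

Let $v,v'$ be nonzero tangent vectors at $y,y'\in M$. We say that $(v,v')$ \emph{follows $F$ up to $\xi$} if for some $z\in\Lambda$:
\begin{itemize}
\item $(y,\mathbb Rv)$ is $\xi$-close to $(z,E^u(z))$, and $y'$ is $\xi$-close to $F(z)$;
\item $\log(|v'|/|v|)$ is $\xi$-close to $\log|DF(z)|$.
\end{itemize}
A sequence of $C^1$ curves $\gamma_t:[0,1]\to M$, $t\ge 0$, follows $F$ up to $\xi$ if all pairs $(\dot\gamma_t(s),\dot\gamma_{t+1}(s))$ do.

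\begin{lem}\label{lem:follow}
For every neighborhood $\mathcal V\subset\mathcal P(M)$ of the set of $u$-states of $Y$ there is $\xi>0$ with the following property. If $(\gamma_t)$ follows $F_Y$ up to $\xi$, then for almost every $s$ all limit points of $\frac1T\sum_{t<T}\delta_{\gamma_t(s)}$ lie in $\mathcal V$.
\end{lem}

\begin{proof}
Let $Z$ be a Lipschitz function on $M$ with negative integral for every $u$-state. By convexity and compactness, it suffices to show that for small $\xi$ the averages of $Z(\gamma_t(s))$ have nonpositive upper limit almost surely.

Put $Z_T=\sum_{t<T}Z\circ F^t$. By Lemma \ref{lem:H}(2) there is $B$, independent of $T$, such that $Z_T$ and $\log|DF^T|$ oscillate by at most $B$ on any segment $I'$ with $|F^T(I')|\le2$. We may also assume that the logarithm of the density of $m_I$ with respect to length oscillates by at most $B$ when $|I|\le2$.

Below, $1\le|I|\le2$. Choose $T_0$ so that $|DF^{T_0}|\ge4$ and $\int Z_{T_0}\,dm_I\le-B-2$ for all $I$. For small $\theta\in(0,1)$ we then have $\int e^{\theta Z_{T_0}}dm_I\le e^{-\theta(B+1)}$. Cutting $F^{T_0}(I)$ into segments of length in $[1,2]$ and iterating, we get
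\[
\int e^{\theta Z_{kT_0}}\,dm_I\le e^{-k\theta}.
\]
Fix $T=kT_0$ with $4e^{3B-k\theta}<1/2$.

Call a \emph{piece} an arc of some $\gamma_t$ of length in $[1,2]$. As $\xi\to0$, a piece and its $T$ successors converge along subsequences to a segment and its $F$-iterates, together with the expansion factors. Hence for small $\xi$ the following hold for every piece.
\begin{itemize}
\item It is expanded by at least $2$ after $T$ steps.
\item The average of $E=\exp(\theta\sum_{j<T}Z\circ\gamma_{t+j})$ with respect to length is at most $2e^{B-k\theta}$.
\item On each subarc that becomes a piece after $T$ steps, $E\,|\dot\gamma_t|/|\dot\gamma_{t+T}|$ varies by a factor at most $2e^{2B}$.
\end{itemize}
By induction on $l$, the average of $\exp(\theta\sum_{j<lT}Z\circ\gamma_{t+j})$ over any piece is at most $2^{-l}$. For large $t$ the curve $\gamma_t$ is a union of pieces. Markov's inequality and the Borel--Cantelli lemma finish the proof.
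\end{proof}

\subsection{From kicks to diffeomorphisms}
Set $w_n(x)=\|Df^n_x\|$.

\begin{lem}\label{lem:resc}
For each $k$ there is $C_k$ such that $\|D^kf^n\|\le C_kw_n^k$ near $\overline U$ for all $n$. Given $x_n\in\overline U$ with $n\to\infty$, there is a subsequence along which $x_n\to x$, $f^n(x_n)\to y\in\Lambda$, and the maps
\[
v\mapsto f^n\big(\exp_{x_n}(v/w_n(x_n))\big)
\]
converge in $C^\infty$ on bounded sets to $\Phi_y\circ L$. Here $L:T_xM\to E^u(y)$ is linear of norm one.
\end{lem}

\begin{proof}
By \eqref{eq:cone} we have $w_j\le C\lambda^{j-n}w_n$ and $\|Df^{n-j-1}\|\circ f^{j+1}\le Cw_n/w_j$ for $j<n$. The chain rule and induction on $k\ge2$ give
\[
\|D^kf^n\|\le C\sum_{j<n}\frac{w_n}{w_j}\,w_j^k\le C_kw_n^k .
\]
In particular the functions $1/w_n$ are uniformly Lipschitz. So $w_n$ varies by a bounded factor on the ball of radius $c/w_n(x)$ about $x$, for some $c>0$. Applying this to $w_{n-j}$ with $j$ large and fixed gives the same on balls of radius $r/w_n(x)$, for any fixed $r$. Thus the rescaled maps are precompact.

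Pass to a subsequence along which $v\mapsto f^{n-j}(\exp_{x_n}(v/w_n(x_n)))$ converges to a map $\Psi_j$ for every $j$. It takes values in $\Lambda$ and its derivative takes values in $E^u$. Hence its image lies in $W(y_j)$, where $y_j=f^{-j}(y)$. Put $a_j=\|Df^j_{|E^u(y_j)}\|$. On a fixed ball, the second derivative of $\Phi_{y_j}^{-1}\circ\Psi_j$ is $O(a_j^{-2})$ as $j\to\infty$. Since
\[
\Phi_y^{-1}\circ\Psi_0=Df^j\circ\Phi_{y_j}^{-1}\circ\Psi_j ,
\]
the left side has zero second derivative. It vanishes at $0$, where its derivative has norm one.
\end{proof}

For a $C^\infty$ diffeomorphism $P$ and a $C^\infty$ vector field $V$ on $M$, define
\[
X[P,V]=\frac{DP^*(V\circ P)}{\|DP\|^2}\ \text{ on }M,\qquad
Y[P,V]=\frac{\langle V\circ P,DP\,e\rangle}{|DP\,e|^2}\,e\ \text{ on }\Lambda .
\]
A kick is \emph{realizable} if it is a finite sum $Y=\sum_l Y[P_l,V_l]$. The class of such sums is stable under multiplication by smooth functions on $M$. To such a sum we associate the smooth fields
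\[
X_n=\sum_lX[P_l\circ f^n,V_l].
\]
The definition of $X[P,V]$ is compatible with constant rescalings of the domain. So in the coordinates $v$ of Lemma \ref{lem:resc},
\begin{equation}\label{eq:Xlim}
X_n\longrightarrow L^*\circ(\Phi_y^*Y)\circ L\quad\text{in $C^\infty$ on bounded sets}.
\end{equation}
Evaluating derivatives at $v=0$, we get, uniformly on $\overline U$,
\begin{equation}\label{eq:Xbounds}
\begin{gathered}
w_n|X_n|\le\sup|Y|+o(1),\qquad \|DX_n\|\le\sup|Y'|+o(1),\\
\|D^2X_n\|\le(\mathrm{Lip}^u(Y')+o(1))\,w_n ,
\end{gathered}
\end{equation}
where $\mathrm{Lip}^u$ is the Lipschitz constant along leaves. Taking $x_n=f^{-n}(y)$ also shows that
\begin{equation}\label{eq:converse}
\sup|Y'|\le\limsup_{n\to\infty}\ \sup_\Lambda\|DX_n\| .
\end{equation}
These statements do not require $Y'$ to be small.

Fix a smooth function $\beta:M\to[0,1]$ supported in $U$ and equal to $1$ near $f(\overline U)$. The \emph{realizations} of $Y$ are the $C^\infty$ diffeomorphisms
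\[
f_n=f\circ\phi_{\beta X_n},
\]
where $\phi_{\beta X_n}$ is the time-one map of $\beta X_n$. By \eqref{eq:Xbounds},
\begin{equation}\label{eq:close}
d_{C^0}(f_n,f)\to0,\qquad \limsup_n d_{C^1}(f_n,f)\le C_*\sup|Y'| ,
\end{equation}
with $C_*$ depending only on $\cN$.

The next proposition describes the statistics of $f_n$. It also transfers an additional kick from $f$ to $f_n$.

\begin{prop}\label{prop:real}
Let $Y$ be an $R$-bounded realizable kick whose realizations lie in $\cN$ for large $n$. Let $u,\ell$ be smooth functions such that $Y=0$ and $d\ell(e)\ne0$ on $\Lambda\cap\supp u$. Put $\sigma=u\nabla\ell$ and $S=Y[\mathrm{Id},\sigma]$, and assume that $Y+S$ is a kick. Let $S_n$ be the field $Y[f^n,\sigma]$ formed with the unstable bundle of $f_n$.
\begin{enumerate}
\item Let $\cO\supset\cS_f(Y)$ be open. For large $n$ and almost every $x\in U$, all limit points of the $f_n$-empirical measures of $x$ lie in $\cO$.
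\item $\limsup_n\sup|S_n'|\le\sup_\Lambda|\nabla_e\sigma|+C_R\sup|\sigma|$.
\item Let $\cO\supset\cS_f(Y+S)$ be open. If $S_n$ is a kick of $f_n$ and $n$ is large, then $\cS_{f_n}(S_n)\subset\cO$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Since $LL^*=\mathrm{Id}$, the map $\Phi_y\circ L$ semiconjugates the flow of the limit field in \eqref{eq:Xlim} to the flow of $Y$. Hence, for $x_n\in f(\overline U)$, the rescaled maps $f^n\circ f_n$ converge in $C^1$ to $F_Y\circ\Phi_y\circ L$. Also $|Lv|\ge C_0^{-1}|v|$ for $v$ in the cone. It follows that
\begin{equation}\label{eq:follows}
\big(Df^nv,\ Df^nDf_nv\big)\text{ follows $F_Y$ up to }o(1),
\end{equation}
uniformly over nonzero $v\in\cC_x$, $x\in f(\overline U)$.

Let $x_t=f_n^t(x)$ and $y_t=f^n(x_t)$. Cover $U$ by open sets foliated by curves tangent to $\cC$. By Lemma \ref{lem:follow} and Fubini's theorem, for large $n$ and almost every $x$, the limit distributions of $(y_t)$ are as close as we wish to the $u$-states of $Y$.

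Since $|X_n|\le C/w_n$, the image under $f^{n-k}$ of a time-one trajectory of $\beta X_n$ has length at most $C\lambda^{-k}$. Thus $d(f^{n-k}x_{t+k},f^{n-k-1}x_{t+k+1})\le C\lambda^{-k}$. Summing over $j\le k<n$,
\begin{equation}\label{eq:shadow}
d\big(x_{t+n},f^{-j}(y_{t+j})\big)\le C\lambda^{-j}.
\end{equation}
Choose first $j$ and then $n$ large. Then \eqref{eq:shadow} and \eqref{eq:Hmu} give (1).

(2) Put $Q=f^n\circ f_n^N$. We apply \eqref{eq:converse} to $f_n$. It suffices to bound, on $\Lambda_{f_n}$ and uniformly in $N$, the right side of
\[
\|DX[Q,\sigma]\|\le\frac{\|D(\sigma\circ Q)\|}{\|DQ\|}+C\sup|\sigma|\,\frac{\|D^2Q\|}{\|DQ\|^2}.
\]
For large $n$, the point $Q(x)$ is close to $\Lambda$ and $DQ/\|DQ\|$ is close to a rank one map onto $E^u$. So the first term is at most $\sup_\Lambda|\nabla_e\sigma|+o(1)$.

Along a time-one trajectory of $X_n$ the function $w_n$ changes by a factor at most $C_R$, because $1/w_n$ is uniformly Lipschitz. Hence \eqref{eq:Xbounds} gives $\|D^2f_n\|\le C_Rw_n$ for large $n$. Using the chain rule, Lemma \ref{lem:resc} and multiplicativity of norms, we get
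\[
\frac{\|D^2Q_x\|}{\|DQ_x\|^2}\le C+C_R\sum_{j<N}\frac{w_n(x_j)}{\|D(f^n\circ f_n^{N-j})_{x_j}\|},\qquad x_j=f_n^j(x).
\]
By Lemma \ref{lem:H}(2) we have $|DF_Y^{j_0}|\ge4$ for some $j_0$ depending only on $f$ and $R$. By \eqref{eq:follows}, for large $n$ the $j$-th term is therefore at most $C_R2^{-(N-j)/j_0}$. This proves (2).

(3) Let $\Gamma$ be the image under $f^n$ of an unstable leaf of $f_n$, and let $\mathbf t$ be its unit tangent. Arcs of $\Gamma$ of bounded length are $C^1$-close to segments of $f$ when $n$ is large. The map $f^n$ carries $S_n$ to the field $u\,d\ell(\mathbf t)\mathbf t$ on $\Gamma$. Along a trajectory $y(s)$ of this field in $\supp u$, the derivative of the time-one map is
\[
\frac{d\ell(\mathbf t)(y(1))}{d\ell(\mathbf t)(y(0))}\,\exp\int_0^1du(\mathbf t)\,d\ell(\mathbf t)\,ds .
\]
This involves only $C^1$ data of $\Gamma$. So the time-one map and its derivative are uniformly close to $\phi_S$ and its derivative.

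The fields $Y$ and $S$ are never both nonzero at a point, so $F_{Y+S}=F_Y\circ\phi_S$. Together with \eqref{eq:follows}, this shows the following for $G=f_n\circ\phi_{S_n}$ and any segment $\gamma$ of $f_n$: the curves $f^n\circ G^t\circ\gamma$ follow $F_{Y+S}$ up to $o(1)$. Moreover $|S_n|\le C/w_n$, so \eqref{eq:shadow} holds for orbits of $G$.

Every ergodic $u$-state of $S_n$ has a set of generic points of positive length in some segment. As in (1), such a $u$-state is close to the convex set $\cS_f(Y+S)$. Hence so are all $u$-states of $S_n$. Finally, the map $H$ associated with $S_n$ tends uniformly to the identity by Lemma \ref{lem:H}(1).
\end{proof}

\subsection{Signals}
We need a phase function and a sparse cross-section.

\begin{lem}\label{lem:section}
\begin{enumerate}
\item There is a smooth $\ell:M\to(0,1)$ which is nonconstant on every segment of length one.
\item For every $N$ there is a compact set $\Sigma\subset\Lambda$ which meets every segment of length one and for which $\Sigma,f(\Sigma),\dots,f^N(\Sigma)$ are pairwise disjoint.
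\end{enumerate}
\end{lem}

\begin{proof}
A leaf contains at most one periodic point, and the space of unit segments is compact. So there are finitely many small compact lamination boxes $B_k\cong\Delta_k\times[0,1]$ such that $B_k,\dots,f^N(B_k)$ are pairwise disjoint for each $k$, and every unit segment contains a plaque $\{z\}\times[0,1]$ of some box.

Near $B_k$ choose a smooth coordinate with nonzero derivative along the plaques. Adding a small, rapidly oscillating function of this coordinate makes any smooth function nonconstant on all plaques of $B_k$. This property is $C^0$-open, so we can treat the boxes one after another. This proves (1).

For (2), suppose that a compact set $\Sigma_{k-1}$ has the required disjointness, meets all plaques of the first $k-1$ boxes, and meets each segment in a finite set. The compact set $\Sigma^*=\bigcup_{|j|\le N}f^j(\Sigma_{k-1})$ misses a point of every plaque of $B_k$. Hence finitely many compact sets $\Delta'\times\{s\}\subset B_k\setminus\Sigma^*$ together meet all these plaques. Adding them to $\Sigma_{k-1}$ gives $\Sigma_k$.
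\end{proof}

Fix $\ell$ and put $\psi=d\ell(e)^2$. By compactness there is $c>0$ such that $\psi\ge c$ on a subsegment of length $c$ of every unit segment. Choose smooth $a,a^+:M\to[0,1]$ such that $a=1$ on $\{\psi\ge c\}$, $a^+=1$ near $\supp a$, and $\psi>0$ on $\Lambda\cap\supp a^+$.

The signals depend on four integers $q,K,N,i$.

\emph{The code.} Fix a nonzero smooth function $\zeta$ supported in $(0,1/q)$, with $\int\zeta=0$ and $\|\zeta\|_{C^3}\le1$. Put $\kappa=\int(\zeta')^2$. For $b\in\{0,\dots,q-1\}^K$ let
\[
\zeta_b(s)=\sum_{j=0}^{K-1}\zeta(s-j-b_j/q).
\]
Let $\mathcal B$ be a maximal set of words any two of which agree in at most $2K/q$ places. Hoeffding's inequality gives $\#\mathcal B\ge\exp(2K/q^2)$. Codes are used in a similar way in \cite{BB} to bound emergence from below.

\emph{The marker.} Take $\Sigma$ from Lemma \ref{lem:section}, with $N^2$ in place of $N$. Choose smooth $\chi_1,\chi_2,\chi_3:M\to[0,1]$ such that $\chi_1=1$ near $\Sigma$, $\chi_{k+1}=1$ near $\supp\chi_k$, and the sets $f^j(\supp\chi_3)$, $0\le j\le N^2$, are pairwise disjoint. Set
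\[
\chi=\chi_1\circ f^{-i},\qquad \chi^+=\chi_2\circ f^{-i},\qquad B=\Lambda\cap\supp\chi^+ .
\]
The first two derivatives of $\chi$ and $\chi^+$ along leaves are $O(\lambda^{-i})$.

\emph{The signals.} Put $\eta=1/\log K$ and
\[
\sigma_b=\frac\eta K\,\chi^+a^+\zeta_b'(K\ell)\,\nabla\ell,\qquad S_b=Y[\mathrm{Id},\sigma_b].
\]
We always take $i$ so large that the first two leafwise derivatives of $\chi^+$ are at most $1$. Then, with $C$ depending only on $f$,
\begin{equation}\label{eq:size}
|\sigma_b|\le C\eta/K,\qquad |\nabla_e\sigma_b|+|S_b'|\le C\eta,\qquad \mathrm{Lip}^u(S_b')\le C\eta K .
\end{equation}

A \emph{background} is an $R$-bounded kick $Y_0$ with $|Y_0'|\le\delta_*/2$ which vanishes on $\bigcup_{j=0}^Nf^j(B)$. A continuous function $h:\Lambda\to[0,1]$ is \emph{$\vartheta$-slow} if $\mathrm{Lip}^u(h)\le\vartheta$ and $|h\circ f-h|\le\vartheta$.

\begin{lem}\label{lem:signal}
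For every $R\geq 1$ there are $q,K_0,N_0$ and $c_1>0$, and for every $N\ge N_0$ there are $m,c_2>0$, such that the following holds. Let $K\ge K_0$ and $\lambda^{-i}\le c_2\eta$. Put
\[
T_b=\chi\cdot\big(a\,\zeta_b(K\ell)-c_1\kappa\eta/2\big),\qquad \tau=c_1\kappa\eta m/8 .
\]
Let $Y_0$ be a background, and assume that $Y_0=0$ or $N\ge K$. Let $S$ be zero or one of the signals $S_{b'}$, $b'\in\mathcal B$. Then for all $\nu\in\cS(Y_0+S)$, $b\in\mathcal B$ and $\vartheta$-slow $h$,
\begin{equation}\label{eq:detect}
\pm\int hT_b\,d\nu\ \ge\ \tau\int h\,d\nu-C'\vartheta ,
\end{equation}
where the sign is $+$ if $S=S_b$ and $-$ otherwise. The constant $C'$ does not depend on $Y_0$, $\nu$, $h$ or $\vartheta$.
\end{lem}

\begin{proof}
Let $F$, $H$ and $m_I$ be associated with $Y=Y_0+S$, and write $\nu=H_*\mu$ with $\mu$ a $u$-state. For large $K$, $Y$ is a kick and $|Y|\le R+1$.

\emph{Step 1: distortion.} We have $J_Y=J_{Y_0}\circ\phi_S+J_S$. The first term is $C_R$-Lipschitz along leaves. The second vanishes outside $B$, is bounded by $C\eta$, and is $C\eta K$-Lipschitz along leaves. For $d^u(y,z)\le2$ the absolute value of \eqref{eq:rho} is therefore at most
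\[
C_R+C_R\,\eta\sum_{k\ge1}\min\{1,K\lambda^{-k/2}\}\le C_R ,
\]
because $\eta\log K=1$. So there are $c_1,C_1>0$, depending only on $f$ and $R$, such that for $1\le|I|\le2$:
\begin{itemize}
\item $\int a\psi\,dm_I\ge c_1$;
\item the image of $a\psi\,m_I$ under $\ell$ has density at most $C_1$.
\end{itemize}
For the second point, note that $I\cap\supp a$ is covered by boundedly many arcs on which $|d\ell(e)|$ is bounded below. We choose $q\geq 3$ with $2C_1/q\le c_1/8$.

\emph{Step 2: one segment.} Suppose that $1\le|I|\le2$ and that $\chi$ is not identically zero on $I$. If $c_2$ is small, then $\chi^+=1$ on the leafwise $1$-neighborhood of $I$.

On $B$ the flow of $Y$ is that of $S$, and it preserves $B$. On $f(B),\dots,f^N(B)$ the field $Y$ vanishes. Hence $F^k=f^k\circ\phi_S$ on $B$ for $1\le k\le N+1$. This has two consequences. First, by Lemma \ref{lem:H}(1),
\[
d^u(H,\phi_S)\le C\lambda^{-N}\big(\sup|Y_0|+\eta/K\big)\quad\text{on }I .
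\]
Second, $F^{-k}(I)$ misses $B$ for $1\le k\le N$. By \eqref{eq:rho}, the density of $m_I$ is then Lipschitz with constant $C_R(1+\eta K\lambda^{-N/2})$.

Write $S=S_{b'}$, with the convention $\zeta_{b'}=0$ if $S=0$. Along a trajectory of $S$ starting in $I\cap\supp a$, the phase $s=K\ell$ satisfies $\dot s=\eta\psi\zeta_{b'}'(s)$. Therefore, on $I$,
\[
\big(a\,\zeta_b(K\ell)\big)\circ H=a\,\zeta_b(K\ell)+\eta\,a\psi\,(\zeta_b'\zeta_{b'}')(K\ell)+O(\mathcal E),
\]
where
\[
\mathcal E=\eta^2+K^{-1}+\eta\lambda^{-N/2}+K\lambda^{-N}\sup|Y_0|
\]
and the implied constants depend only on $f$ and $R$.

We integrate against $m_I$. The function $\zeta_b$ has a bounded primitive, so integration by parts shows that the first term contributes $O(\mathcal E)$. For the second term there are two cases.
\begin{itemize}
\item If $b'=b$, then $(\zeta_b')^2-\kappa$ has a bounded primitive on $[0,K]$. The contribution is $\eta\kappa\int a\psi\,dm_I+O(\mathcal E)$, which is at least $c_1\kappa\eta-O(\mathcal E)$.
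\item Otherwise $\zeta_b'\zeta_{b'}'\ge0$ and $\int_0^1(\zeta_b'\zeta_{b'}')(Kt)\,dt\le2\kappa/q$. The contribution is at most $c_1\kappa\eta/8$.
\end{itemize}
If $K_0$ and $N_0$ are large, the errors $O(\mathcal E)$ add up to at most $c_1\kappa\eta/8$.

Both $\chi$ and $\chi\circ H$ differ from the same constant on $I$ by $O(\lambda^{-i})$. We conclude that
\begin{equation}\label{eq:seg}
\pm\int T_b\circ H\,dm_I\ge\frac{c_1\kappa\eta}4\int\chi\,dm_I-C''\lambda^{-i},
\end{equation}
where $C''$ depends only on $f$, $R$ and $N$. This inequality also holds when $\chi$ vanishes on $I$.

\emph{Step 3: integration.} On segments of bounded length, $h$ and $h\circ H$ differ from the same constant by $O(\vartheta)$. Integrating \eqref{eq:seg} over a decomposition of $\mu$, and enlarging $C''$, we get
\begin{equation}\label{eq:int}
\pm\int hT_b\,d\nu\ge\frac{c_1\kappa\eta}4\int h\chi\,d\nu-C''\lambda^{-i}\int h\,d\nu-C'\vartheta .
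\end{equation}

Fix $j$, depending only on $f$, $R$ and $N$, so large that $\chi_1\circ f^{-j}\circ H=1$ within leaf distance $1$ of $f^j(\Sigma)$. There is $r\geq 2$ such that every segment of length $r$ meets $f^j(\Sigma)$. By Step 1 there is then $m>0$, depending only on $f$, $R$ and $N$, such that $\int\chi_1\circ f^{-j}\circ H\,dm_I\ge m$ whenever $r\le|I|\le2r$. Since $\nu$ is $f$-invariant and $h$ is $\vartheta$-slow,
\[
\int h\chi\,d\nu\ge\int h\cdot(\chi_1\circ f^{-j})\,d\nu-|i-j|\vartheta\ge m\int h\,d\nu-C'\vartheta .
\]
Choose $c_2$ so that also $C''c_2\le c_1\kappa m/8$. Then \eqref{eq:int} gives \eqref{eq:detect}.
\end{proof}

\begin{prop}\label{prop:many}
For every $\delta\in(0,1)$ there are $\epsilon\in(0,\delta)$ and at least $\exp(\epsilon^{-1+\delta})$ realizable kicks $Y$ with $|Y'|\le\delta$ whose sets $\cS(Y)$ are at mutual distance at least $3\epsilon$.
\end{prop}

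\begin{proof}
Apply Lemma \ref{lem:signal} with $R=1$, $N=N_0$, $Y_0=0$, $h=1$ and $i=O(\log\log K)$. Then $\tau\ge c/\log K$ for some $c>0$, and the Lipschitz constant of $T_b$ on $M$ is at most $K(\log K)^{C}$. By \eqref{eq:detect}, the sets $\cS(S_b)$, $b\in\mathcal B$, are at mutual distance at least $K^{-1}(\log K)^{-C-2}$ for large $K$. There are at least $\exp(2K/q^2)$ of them, and $|S_b'|\le C/\log K$. Take $K$ large.
\end{proof}

\subsection{The relay}

\begin{prop}\label{prop:relay}
Let $0<\delta\le\delta_*/4$, and assume that the $C^1$ ball of radius $3C_*\delta$ about $f$ lies in $\cN$. Let $Y_1,\dots,Y_p$ be realizable kicks with $|Y_b'|\le\delta$, let $\cO_b\supset\cS_f(Y_b)$ be open sets, and let $0<\delta'\le\delta_*$. Then this ball contains $C^\infty$ diffeomorphisms $\tilde f$, arbitrarily $C^0$-close to $f$, such that:
\begin{enumerate}
\item for almost every $x\in U$, all limit points of the $\tilde f$-empirical measures of $x$ lie in $\cO_1$;
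\item $\tilde f$ has realizable kicks $\tilde Y_1,\dots,\tilde Y_p$ with $|\tilde Y_b'|\le\delta'$ and $\cS_{\tilde f}(\tilde Y_b)\subset\cO_b$.
\end{enumerate}
\end{prop}

\begin{proof}
Consider fields $\sum_b\pi_bY_b$, where the $\pi_b\ge0$ are smooth, $\sum_b\pi_b\le1$, and the first two leafwise derivatives of each $\pi_b$ are at most $1/K$. There is $R\geq 1$ such that, for all large $K$, every such field is an $R$-bounded realizable kick with derivative at most $2\delta$.

We use Lemma \ref{lem:signal} with this $R$ and with $N=K$. Label $p-1$ distinct words of $\mathcal B$ by $2,\dots,p$, and put $\sigma_1=0$, $S_1=0$. We choose $K$ large, then $i$ large, and then a further large integer $W$.

\emph{Step 1: the controlled kick.} For $2\le b\le p$ define the smooth functions
\[
A_b=\frac1W\sum_{j=0}^{W^2}\Big(1-\frac1W\Big)^jT_b\circ f^{-j}.
\]
They only involve the past, so their first two leafwise derivatives are $O(1/W)$. Moreover,
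\begin{equation}\label{eq:A}
A_b-A_b\circ f^{-1}=\frac{T_b-A_b}{W}+O(W^{-2}).
\end{equation}
Let $\omega:\mathbb R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,-\tau/2]$ and to $1$ on $[\tau/2,\infty)$. Put $\omega_1=1$ and $\omega_b=\omega\circ A_b$ for $b\ge2$. Define
\[
\pi_b=\omega_b\prod_{b'>b}(1-\omega_{b'})\prod_{j=0}^N(1-\chi_3\circ f^{-i-j}),\qquad Y_0=\sum_{b=1}^p\pi_bY_b .
\]
For large $i$ and $W$ the functions $\pi_b$ satisfy the conditions above. They vanish on $\bigcup_{j=0}^Nf^j(B)$, so $Y_0$ is a background.

\emph{Step 2: the signal is recognized.} Let $\mu$ be a $u$-state of $Y_0+S_b$, where $1\le b\le p$, and let $\nu=H_*\mu$. We claim that
\begin{equation}\label{eq:recog}
\int(1-\pi_b)\,d\mu\le C_R/K .
\end{equation}
Fix $b'\ge2$. Put $(A,T)=(A_{b'},T_{b'})$ if $b'=b$, and $(A,T)=(-A_{b'},-T_{b'})$ otherwise. Let $\theta:\mathbb R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,\tau/2]$ and to $0$ on $[3\tau/4,\infty)$. Let $\Theta$ be a primitive of $\theta$.

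The function $\Theta(A)-\Theta(A\circ f^{-1})$ has zero $\nu$-integral. So \eqref{eq:A} gives
\[
\int\theta(A)(T-A)\,d\nu=O(1/W).
\]
The function $h=\theta(A)$ is $O(1/W)$-slow. By \eqref{eq:detect},
\[
\frac{3\tau}4\int h\,d\nu\ge\int hA\,d\nu\ge\tau\int h\,d\nu-O(1/W).
\]
Here it is essential that $C'$ does not depend on the background, which changes with $W$. We obtain $\nu\{A\le\tau/2\}=O(1/W)$.

Thus $\omega_b=1$ and $\omega_{b'}=0$ for all $b'>b$, outside a set of $\nu$-measure $O(1/W)$. The last product in the definition of $\pi_b$ differs from $1$ on a set of $\nu$-measure at most $(N+1)/N^2$. Finally, $|\pi_b\circ H-\pi_b|\le C_R/K$. This proves \eqref{eq:recog} for large $W$.

\emph{Step 3: statistics of the controlled kick.} We claim that for large $K$,
\begin{equation}\label{eq:inO}
\cS_f(Y_0+S_b)\subset\cO_b,\qquad b=1,\dots,p .
\end{equation}
Let $\mu_K$ be a $u$-state of the kick $Y_0+S_b$ constructed for the value $K$. Suppose that $\mu_K\to\mu$ along a sequence $K\to\infty$. By \eqref{eq:size} and the leafwise bounds on the $\pi_b$,
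\[
d^u(F_{Y_0+S_b},F_{Y_b})\le C_R\,(1-\pi_b+1/K).
\]
Together with \eqref{eq:recog}, this shows that $\mu$ is $F_{Y_b}$-invariant. By Step 1 in the proof of Lemma \ref{lem:signal}, the $\mu_K$ are integrals of measures with uniformly bounded densities on segments of length in $[1,2]$. The same is then true of $\mu$, so $\mu$ is a $u$-state of $Y_b$. By \eqref{eq:Hmu}, the corresponding measures $H_*\mu_K$ converge to an element of $\cS_f(Y_b)$. This proves \eqref{eq:inO}.

\emph{Step 4: realization.} Fix $K$ so large that \eqref{eq:inO} holds and the bound in Proposition \ref{prop:real}(2) is less than $\delta'$ for every $\sigma_b$. This is possible by \eqref{eq:size}, since $R$ does not depend on $K$. Let $\tilde f=f_n$ be a realization of $Y_0$ with $n$ large. Let $\tilde Y_b$ be the field $Y[f^n,\sigma_b]$ formed with the unstable bundle of $\tilde f$. All the assertions follow from \eqref{eq:close} and Proposition \ref{prop:real}.
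\end{proof}

\subsection{Proof of Theorem B}\label{sec:end}
Choose $\delta_0\le\min\{\delta_*/4,1/2\}$ so small that the closed $C^1$ ball of radius $6C_*\delta_0$ about $f_0$ lies in $\cN$ and in the given open set. Put $\delta_k=2^{-k}\delta_0$ and $\alpha_k=1-\delta_k$.

At the start of stage $k\ge0$ we have a $C^\infty$ diffeomorphism $f_k$ and families $\mathcal F_0,\dots,\mathcal F_{k-1}$, whose elements we call \emph{targets}. For each target $\cO$, the map $f_k$ has a realizable kick $Y$ with $|Y'|\le\delta_k$ and $\cS_{f_k}(Y)\subset\cO$.

Apply Proposition \ref{prop:many} to $f_k$ and $\delta_k$. It gives a number $\epsilon_k$ and finitely many new kicks. Let $\mathcal F_k$ consist of the open $\epsilon_k$-neighborhoods of their sets $\cS_{f_k}(Y)$. Statements (1) and (2) of Theorem B hold for this family.

Select a target $\cO^{(k)}\in\mathcal F_0\cup\dots\cup\mathcal F_k$, following a schedule in which every target is selected infinitely often. Apply Proposition \ref{prop:relay} to all current targets, with $\cO_1=\cO^{(k)}$, $\delta=\delta_k$ and $\delta'=\delta_{k+1}$. We obtain $f_{k+1}$, with $d_{C^1}(f_{k+1},f_k)\le3C_*\delta_k$, which satisfies the inductive hypothesis. By part (1) of that proposition there is $t_k>k$ such that
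\begin{equation}\label{eq:time}
\Leb\{x\in U:\delta_x^{t_k}\notin\cO^{(k)}\}<2^{-k}
\end{equation}
for the empirical measures of $f_{k+1}$. Here we may take for $U$ the original trapping region, since the limit points of empirical measures are constant along orbits.

Since $\cO^{(k)}$ is open, \eqref{eq:time} holds for all maps in some closed $C^0$ ball about $f_{k+1}$. Proposition \ref{prop:relay} allows us to keep all later maps $f_j$ in the interior of this ball.

The sequence $f_k$ converges in $C^1$ to a diffeomorphism $g$ in the given open set, and $g$ satisfies \eqref{eq:time} for every $k$. For a target $\cO$, the times $t_k$ with $\cO^{(k)}=\cO$ give Statement (3). \qed

\section{Emergence}\label{sec:em}

\begin{proof}[Proof of Theorem A]
Let $g$ be given by Theorem B. There are countably many targets. By Statement (3) and the Borel--Cantelli lemma, for almost every $x\in U$ the sequence $\delta_x^n$ enters every target infinitely often.

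Fix such an $x$, and suppose that $\mu_1,\dots,\mu_N$ satisfy
\[
\limsup_{n\to\infty}\min_jd_W(\delta_x^n,\mu_j)\le\epsilon_k/3 .
\]
Then each $\cO\in\mathcal F_k$ is at distance at most $\epsilon_k/3$ from some $\mu_j$. By Statement (2), no $\mu_j$ serves two different elements of $\mathcal F_k$. Hence
\[
\mathscr E_{g,x}(\epsilon_k/3)\ge\#\mathcal F_k\ge\exp(\epsilon_k^{-\alpha_k}).
\]
Since $\epsilon_k\to0$ and $\alpha_k\to1$, the first assertion follows.

Now suppose that
\[
\limsup_{n\to\infty}\int\min_jd_W(\delta_x^n,\mu_j)\,d\Leb(x)\le\Leb(U)\,\epsilon_k/3 .
\]
Evaluating along the times of Statement (3), we see again that each $\cO\in\mathcal F_k$ is at distance at most $\epsilon_k/3$ from some $\mu_j$. Therefore
\[
\mathscr E_{g,\Leb}\big(\Leb(U)\,\epsilon_k/3\big)\ge\exp(\epsilon_k^{-\alpha_k}),
\]
which gives the second assertion.
\end{proof}

\end{document}
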